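# Global weak solutions of the generic compressible two-fluid model without capillarity in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-conservative two-fluid model with two velocities, one pressure and degenerate viscosities has global weak solutions on the torus in dimensions two and three, for arbitrarily large data and without capillary forces. Vacuum and single-phase regions are allowed. The viscosities may differ, the adiabatic exponents are unrestricted, and any number of phases is permitted. The solutions satisfy the physical energy inequality. We also prove relaxation of the pressure and, under drag, of the velocities.

## 1. The problem and the results

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\le3$, consider $N$ phases governed by
$$
\begin{cases}
\partial_tR_i+\operatorname{div}(R_iu_i)=0,\\
\partial_t(R_iu_i)+\operatorname{div}(R_iu_i\otimes u_i)+\alpha_i\nabla P=\operatorname{div}(2\nu_iR_iDu_i)+\sum_jf_{ij}(\mathbf R)(u_j-u_i),\\
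R_i=\alpha_i\rho_i(P),\qquad \sum_i\alpha_i=1 .
\end{cases}\tag{1.1}
$$
Here $\alpha_i$ is the volume fraction of phase $i$, $\rho_i(\cdot)$ is its equation of state, and $P$ is the common pressure. The $\nu_i>0$ are constants, $\mathbf R=(R_1,\dots,R_N)$, and $Du$ is the symmetric part of $\nabla u=(\partial_lu_k)_{kl}$.

For $N=2$ and $f_{ij}=0$, this is the generic two-fluid model of Bresch, Desjardins, Ghidaglia and Grenier [1] with the capillary forces $\sigma_iR_i\nabla\Delta R_i$ removed.

### Previous results

- In [1], global weak solutions on $\mathbb T^3$ were obtained **with capillarity**, for $P=A_i\rho_i^{\gamma_i}$ with $1<\gamma_i<6$.
- Bresch, Huang and Li [2] removed capillarity **in one dimension**, for $\gamma_i>1$.
- In several dimensions without capillarity, global solutions are known **near equilibrium**, for constant viscosities. See Wu–Yao–Zhang [3] and Shou–Wu–Yao–Zhang [4].
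- Other large-data results concern high capillarity [5], models with a single velocity [6, 7], or a single fluid [8, 9].

The multi-dimensional large-data problem without capillarity is pointed out in the introduction of [4]. The recent account in [10] still lists only [1, 2] for weak solutions. We solve this problem for the viscosity law of [1].

### Assumptions

**(H1)** Each $\rho_i$ is smooth and positive on $(0,\infty)$, with $\rho_i'>0$. Put $\rho_i(0)=\rho_i(0+)$. The bulk modulus $K_i=\rho_i/\rho_i'$ satisfies $K_i(p)\le C_0(p+\rho_i(0))$. At least one phase is a *gas*, meaning that $\rho_i(0)=0$.

This covers all laws $P=A_i\rho_i^{\gamma_i}-\pi_i$ with $A_i>0$, $\gamma_i\ge1$, $\pi_i\ge0$ and at least one $\pi_i=0$. In particular it covers liquid–gas mixtures.

**(H2)** The functions $f_{ij}=f_{ji}$ are continuous on $[0,\infty)^N$ and smooth in its interior, and $0\le f_{ij}\le\Lambda\min(R_i,R_j)$.

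The main example, which includes the absence of drag, is
$$
f_{ij}=\kappa R_iR_j/\varrho,\qquad \varrho=\textstyle\sum_kR_k,\qquad\kappa\ge0. \tag{1.2}
$$

For $\mathbf R\in[0,\infty)^N$ define the pressure and the free energy by
$$
P(\mathbf R)=\inf\Big\{p>0:\sum_i\frac{R_i}{\rho_i(p)}\le1\Big\},\qquad
F(\mathbf R)=\sup_{p>0}\Big\{\sum_iR_ih_i(p)-p+1\Big\},
$$
where $h_i(p)=\int_1^p ds/\rho_i(s)$. Put $\alpha_i=R_i/\rho_i(P)$ when $\rho_i(P)>0$. Where $P=0$, divide the remaining volume equally among the gases. This choice does not affect the equations, since $\nabla P=0$ a.e. on $\{P=0\}$. The last line of (1.1) then holds identically.

We assume that the data satisfy
$$
R_i^0\ge0,\qquad \sqrt{R_i^0}\in H^1,\qquad \sqrt{R_i^0}\,u_i^0\in L^2,\qquad F(\mathbf R^0)\in L^1. \tag{1.3}
$$
For $P=A_i\rho_i^{\gamma_i}$ with $\gamma_i>1$, $F$ equals the usual internal energy $\sum\alpha_iP/(\gamma_i-1)$ up to an affine function of $\mathbf R$. The last condition in (1.3) then means $R_i^0\in L^{\gamma_i}$.

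Throughout, $Q=(0,T)\times\mathbb T^d$, $\Pi=\sqrt{1+P}$, and
$$
\mathcal V=L^\infty(0,T;L^2)\cap L^2(0,T;H^1)\subset L^{10/3}(Q).
$$
The energy is $E=\int\big(\sum_i\frac12R_i|u_i|^2+F(\mathbf R)\big)$.

**Definition.** A *global weak solution* is a family $(R_i,u_i)$, with $R_i\ge0$, such that the following hold for every $T$ and $i$.

1. $R_i\in C([0,T];L^1)$, $R_i(0)=R_i^0$, $\sqrt{R_i}\in L^\infty H^1$, $\sqrt{R_i}u_i\in L^\infty L^2$, and $\Pi\in\mathcal V$. In particular $\nabla P\in L^{5/4}(Q)$.
2. There is $G_i\in L^2(Q)$, vanishing on $\{R_i=0\}$, such that
$$\nabla(R_iu_i)=\sqrt{R_i}\,G_i+2\sqrt{R_i}u_i\otimes\nabla\sqrt{R_i}. \tag{1.4}$$
This is the usual meaning of $G_i=\sqrt{R_i}\nabla u_i$ in the presence of vacuum [14]. We write $G_i^s$ for its symmetric part.
3. The continuity equation holds in distributions, and for all $\psi\in C_c^\infty([0,T)\times\mathbb T^d;\mathbb R^d)$,
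$$
\int R_i^0u_i^0\cdot\psi(0)+\iint\Big[R_iu_i\cdot\partial_t\psi+\big(R_iu_i\otimes u_i-2\nu_i\sqrt{R_i}G_i^s\big):\nabla\psi\Big]
=\iint\Big[\alpha_i\nabla P+\sum_jf_{ij}(u_i-u_j)\Big]\cdot\psi .
$$

### New results

**Theorem 1 (existence).** Assume (H1), (H2) and (1.3). Then (1.1) has a global weak solution such that, for a.e. $t>0$,
$$
E(t)+\int_0^t\!\!\int\Big(\sum_i2\nu_i|G_i^s|^2+\sum_{i<j}f_{ij}|u_i-u_j|^2\Big)\le E(0). \tag{1.5}
$$

**Theorem 2 (relaxation).** Assume also (1.2). Put $M_i=\int R_i^0$, and suppose that some gas has positive mass. Let
$$P_\infty=P(M_1,\dots,M_N)>0,\qquad u_\infty=\frac{\sum_i\int R_i^0u_i^0}{\sum_iM_i}.$$
For the solution constructed in Theorem 1, $P(t)\to P_\infty$ in measure as $t\to\infty$, and
$$
\int_0^\infty\big\|\sqrt{1+P}-\sqrt{1+P_\infty}\big\|_{H^1}^2\,dt<\infty .
$$
If $\kappa>0$, then also $\int_0^\infty\|R_i(u_i-u_\infty)\|_{L^1}^2\,dt<\infty$ for every $i$.

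**Theorem 3 (capillarity).** Theorems 1 and 2 remain true if the forces $\sigma_iR_i\nabla\Delta R_i=\sigma_i[\nabla(R_i\Delta R_i)-\Delta R_i\nabla R_i]$, $\sigma_i\ge0$, are added to the right side of the momentum equations. For each $i$ with $\sigma_i>0$, one assumes $R_i^0\in H^1$, adds $\frac{\sigma_i}2\int|\nabla R_i|^2$ to $E$, and obtains $R_i\in L^2(0,T;H^2)$.

Theorem 3 removes the restriction $\gamma_i<6$ of [1]. We make no claim about uniqueness or about constant viscosities.

### Method and credit

Our starting point is the work of Wang and Shou [11] on two fluids with separate pressures, coupled by drag. For one phase they obtain a Bresch–Desjardins estimate through an effective velocity $w=u+a\nabla\log R$, absorbing the drag. For the other phase they exclude vacuum in the approximation by combining artificial density diffusion with the damping $\varepsilon|u|^8u$.

We merge these two devices. The continuity equation is already parabolic when written in terms of $w$, so we damp $w$ and leave that equation unchanged. Two further points make this work for (1.1).

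- We use the same constant $a$ for every phase, whatever the $\nu_i$. The non-conservative pressure terms then add up to a square.
- We switch the damping off where it would inject physical energy. There the velocity $u$ already points down the density gradient, so the density bounds survive.

The entropy with a free parameter $a$ is the $\kappa$-entropy of Bresch, Desjardins and Zatorska [12]. Galerkin approximation of an effective velocity appears in [12, 13]. The last limit uses the velocity renormalization of Lacroix-Violet and Vasseur [14], and Section 7 uses a density cutoff as in [15].

We use the Aubin–Lions–Simon lemma [16, Corollary 4] in the following form. Let $X\Subset B\subset Y$ be Banach spaces. A sequence bounded in $L^pX$, $p<\infty$, with time derivatives bounded in $L^1Y$, is precompact in $L^pB$. A sequence bounded in $L^\infty X$, with time derivatives bounded in $L^rY$ for some $r>1$, is precompact in $C([0,T];B)$.

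## 2. Pressure and free energy

**Lemma 4.** On $[0,\infty)^N$, $P$ is continuous, and $F$ is nonnegative, convex and lower semicontinuous. On $(0,\infty)^N$ both are smooth and $P>0$. There, with $1/K:=\sum_i\alpha_i/K_i(P)$,
$$
\partial_{R_i}F=h_i(P),\qquad \sum_i\frac{dR_i}{\rho_i(P)}=\frac{dP}K, \tag{2.1}
$$
$$
P\le C(1+F),\qquad K\le C(1+P),\qquad \alpha_i^2K\le C_0P\ \text{ if phase $i$ is a gas}. \tag{2.2}
$$

*Proof.* By (H1), $\log\frac{\rho_i(p)}{\rho_i(p/2)}=\int_{p/2}^p\frac{ds}{K_i(s)}\ge c>0$ for $p\ge1$. Hence $\rho_i(p)\to\infty$ as $p\to\infty$, and $P$ is finite.

For $p>0$, we have $P(\mathbf R)<p$ exactly when $\sum R_i/\rho_i(p)<1$, and $P(\mathbf R)>p$ exactly when this sum exceeds $1$. So $P$ is continuous. The function $F$ is a supremum of affine functions, and the choice $p=1$ gives $F\ge0$.

On $(0,\infty)^N$, the presence of a gas makes $P$ the unique positive root of $\sum R_i/\rho_i(P)=1$. It is smooth by the implicit function theorem, and it is the maximizer in the definition of $F$. Differentiation gives (2.1). For $P\ge2$,
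$$
F=\sum_i\alpha_i\int_1^P\Big(\frac{\rho_i(P)}{\rho_i(s)}-1\Big)ds\ge(e^c-1)(P/2-1).
$$
Finally, $K\le\max_iK_i$ and $\alpha_iK\le K_i$. This proves (2.2). ∎

## 3. The approximate system

Fix $a=\min_i\nu_i$ and $0<\varepsilon\le\frac12$. Define
$$
v_i=\nabla\log R_i,\qquad w_i=u_i+av_i,\qquad \zeta_i=\big(|w_i|^2-(1-\varepsilon)a^2|v_i|^2\big)_+ .
$$
We omit the index $i$ when only one phase is involved. The function $\zeta$ has three properties:
$$
\zeta\le|w|^2, \tag{3.1}
$$
$$
2a\,u\cdot v\le\zeta-\varepsilon a^2|v|^2, \tag{3.2}
$$
$$
u\cdot w\ge-\varepsilon|w|^2\quad\text{and}\quad|u|\le3|w|\qquad\text{on }\{\zeta>0\}. \tag{3.3}
$$
Inequality (3.2) follows from $2a\,u\cdot v=|w|^2-|u|^2-a^2|v|^2$. On $\{\zeta>0\}$ we have $a^2|v|^2\le(1+2\varepsilon)|w|^2$. Together with $2u\cdot w=|u|^2+|w|^2-a^2|v|^2$, this gives (3.3).

The approximate system is
$$
\partial_tR_i+\operatorname{div}(R_iu_i)=0,\qquad \partial_t(R_iu_i)+\operatorname{div}(R_iu_i\otimes u_i)=\operatorname{div}S_i+g_i, \tag{3.4}
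$$
where
$$
S_i=2\nu_iR_iDu_i+\varepsilon R_i\nabla w_i,\qquad g_i=-\alpha_i\nabla P+\sum_jf_{ij}(u_j-u_i)-\varepsilon\zeta_i^4w_i .
$$
Its entropy and dissipation are
$$
H=\int\Big[\sum_i\Big(\frac12R_i|w_i|^2+\frac{a(2\nu_i-a)}2R_i|v_i|^2\Big)+F(\mathbf R)\Big],
$$
$$
\mathcal D=\int\Big[\sum_i\big(aR_i|\nabla u_i|^2+\varepsilon R_i|\nabla w_i|^2+\varepsilon\zeta_i^4|w_i|^2\big)+a\frac{|\nabla P|^2}K+\sum_{i<j}f_{ij}|u_i-u_j|^2\Big].
$$
Since $2\nu_i-a\ge a$, the entropy $H$ controls $\int R_i|u_i|^2$ and $\int|\nabla\sqrt{R_i}|^2$.

With a standard mollifier $\eta_\varepsilon$, take the smooth data
$$
R_i^{0,\varepsilon}=(1-\varepsilon)\eta_\varepsilon*R_i^0+\varepsilon,\qquad R_i^{0,\varepsilon}u_i^{0,\varepsilon}=(1-\varepsilon)\eta_\varepsilon*(R_i^0u_i^0).
$$
The integrands of $E$ and $H$ are convex functions of $(R_i,R_iu_i,\nabla R_i)_i$. Jensen's inequality therefore gives
$$
E^\varepsilon(0)\le E(0)+C\varepsilon,\qquad H^\varepsilon(0)\le C. \tag{3.5}
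$$

**Proposition 5.** System (3.4) has a global distributional solution with these data. For every $T$, it satisfies $\log R_i\in L^\infty(Q)\cap C([0,T];L^2)$, $u_i,v_i\in\mathcal V$, and
$$
\operatorname*{ess\,sup}_{(0,T)}H+\int_0^T\mathcal D\le B_T. \tag{3.6}
$$
The constant $B_T$ is independent of $\varepsilon$. Under (1.2) it is also independent of $T$.

*Proof.* **Step 1: Galerkin approximation.** Let $X_n$ be the space of $\mathbb R^d$-valued trigonometric polynomials of degree at most $n$. Given $w\in C([0,\tau];X_n)$, solve the linear equation
$$
\partial_tR+\operatorname{div}(Rw)=a\Delta R,\qquad R(0)=R^{0,\varepsilon}.
$$
The solution is smooth in $x$. By the maximum principle it is positive, with
$$\|\log R(t)\|_\infty\le\|\log R(0)\|_\infty+\int_0^t\|\operatorname{div}w\|_\infty .$$
Put $u=w-av$. Then $\partial_tR+\operatorname{div}(Ru)=0$ holds exactly. Taking the gradient of $\partial_t\log R+u\cdot v=-\operatorname{div}u$ gives
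$$
\partial_t(Rv)+\operatorname{div}(Rv\otimes u)=-\operatorname{div}(R\nabla u^{\mathsf T}). \tag{3.7}
$$
Hence the momentum equation in (3.4), tested with $\psi\in X_n$, is equivalent to
$$
\frac d{dt}\int Rw\cdot\psi=\int\big(Rw\otimes u+aR\nabla u^{\mathsf T}-S\big):\nabla\psi+\int g\cdot\psi. \tag{3.8}
$$
We impose (3.8) for all phases, with $w(0)$ the $L^2$ projection of $u^{0,\varepsilon}+a\nabla\log R^{0,\varepsilon}$ onto $X_n$. For large $n$, (3.5) gives $H(0)\le C$.

The matrix of the form $\int R\,\psi\cdot\psi'$ on $X_n$ is invertible. Its inverse and the right side of (3.8) are locally Lipschitz functions of the $w_i\in X_n$ and the positive $R_i\in C^2$. On bounded sets, $w\mapsto R$ maps $C([0,\tau];X_n)$ to $C([0,\tau];C^2)$ with Lipschitz constant $O(\tau)$. The contraction principle, applied to the time integral of (3.8), gives a local solution that is $C^1$ in time.

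**Step 2: the entropy estimate.** By (3.7) and the symmetry of $\nabla v$,
$$
\frac d{dt}\int\frac12R|v|^2=\int R\,Du:\nabla v .
$$
With $Au=\nabla u-Du$, we have the pointwise identity
$$
(2\nu Du-a\nabla u^{\mathsf T}):\nabla w=(2\nu-a)|Du|^2+a|Au|^2+a(2\nu-a)Du:\nabla v .
$$
The first two terms on the right add up to at least $a|\nabla u|^2$. By (2.1) and the continuity equations,
$$
\sum_i\int\alpha_i\nabla P\cdot u_i=\frac d{dt}\int F,\qquad \sum_i\alpha_i\nabla P\cdot v_i=\frac{|\nabla P|^2}K. \tag{3.9}
$$
Testing (3.8) with $w_i$ and summing over $i$, we obtain
$$
H'+\mathcal D\le J:=a\sum_{i,j}\int f_{ij}(u_j-u_i)\cdot v_i=-a\sum_{i<j}\int f_{ij}(u_i-u_j)\cdot(v_i-v_j).
$$
Young's inequality and (H2) give $J\le\frac12\mathcal D+2N\Lambda H$. Gronwall's lemma yields (3.6).

Under (1.2), put $\bar u=\sum_jR_ju_j/\varrho$. Then
$$
J=a\kappa\sum_i\int(\bar u-u_i)\cdot\nabla R_i=-a\kappa\frac d{dt}\int\sum_iR_i\log\frac{R_i}\varrho .
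$$
The last integrand lies between $-\varrho\log N$ and $0$, and $\int\varrho$ is conserved. So in this case $B_T$ is independent of $T$.

**Step 3: the Galerkin solution is global.** On a bounded time interval, $\sqrt R$ is bounded in $H^1$ and $\int R$ is a positive constant. Thus $R(t)$ stays in a compact set of nonzero, nonnegative $L^1$ functions. A nonzero trigonometric polynomial vanishes only on a null set. By compactness,
$$\int R(t)|\psi|^2\ge c_n\|\psi\|_{X_n}^2\qquad(\psi\in X_n).$$
So (3.6) bounds $w$ in $X_n$. It follows that $R$ is bounded below and bounded in every $C^k$, and the solution can be continued.

**Step 4: density bounds independent of $n$.** In this step and the next, constants may depend on $\varepsilon$ and $T$. By (3.1) and (3.6), $\zeta$ is bounded in $L^5(Q)$.

Let $p$ be real with $|p|\ge2$, and put $y=R^{p/2}$. Since $p^2/2\le p(p-1)\le2p^2$, inequality (3.2) gives
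$$
\frac d{dt}\int R^p=p(p-1)\int R^p\,u\cdot v\le\frac{p^2}a\|\zeta\|_5\|y\|_{5/2}^2-\varepsilon a\|\nabla y\|_2^2 .
$$
By interpolation and the Sobolev inequality,
$$\|y\|_{5/2}^2\le C\|y\|_1^{14/25}\big(\|\nabla y\|_2+\|y\|_1\big)^{36/25}.$$
Young's inequality with exponents $25/7$ and $25/18$ then yields
$$
\frac d{dt}\int R^p\le C|p|^8\big(1+\|\zeta\|_5^5\big)\Big(\int R^{p/2}\Big)^2. \tag{3.10}
$$
Let $Z_k$ be the largest of $\exp(2^k\|\log R(0)\|_\infty)$, $\sup_{t\le T}\int R^{2^k}$ and $\sup_{t\le T}\int R^{-2^k}$. For $p=\pm2$, the Cauchy–Schwarz inequality and Gronwall's lemma in (3.10) give $Z_1\le C$. For $k\ge2$, integrating (3.10) gives $Z_k\le C2^{8k}Z_{k-1}^2$. Hence $2^{-k}\log Z_k$ is bounded, and
$$
\|\log R\|_{L^\infty(Q)}\le C .
$$

**Step 5: the limit $n\to\infty$.** By Step 4 and (3.6), $u_n$ and $w_n$ are bounded in $\mathcal V$. So is $v_n=(w_n-u_n)/a$. Moreover, $\partial_t\log R_n=-\operatorname{div}u_n-u_n\cdot v_n$ is bounded in $L^{5/3}(Q)$. Along a subsequence, $\log R_n$ therefore converges in $L^2H^1\cap C([0,T];L^2)$, and $w_n\rightharpoonup w$ in $L^2H^1$.

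The term $\zeta_n^4w_n=\zeta_n^2\cdot\zeta_n^2w_n$ is bounded in $L^{10/9}(Q)$. By (3.8), $\int R_nw_n\cdot\psi$ is bounded in $W^{1,10/9}(0,T)$ for each trigonometric polynomial $\psi$. Since $R_nw_n$ is also bounded in $L^\infty L^2$, it converges to $Rw$ in $L^2H^{-1}$. Consequently
$$\iint R_n|w_n|^2\to\iint R|w|^2 .$$
Thus $\sqrt{R_n}w_n$ converges strongly in $L^2(Q)$, and so do $w_n$ and $u_n$.

After a further extraction, $\zeta_n^4w_n\to\zeta^4w$ a.e., hence in $L^1(Q)$. The values of $\mathbf R_n$ stay in a compact subset of $(0,\infty)^N$, so the pressure and drag terms converge in $L^2(Q)$. Also $S_n\rightharpoonup S$ in $L^2(Q)$. The limit therefore solves (3.4) with the stated data, and (3.6) follows by lower semicontinuity. A diagonal argument in $T$ completes the proof. ∎

## 4. Renormalization and energy at fixed $\varepsilon$

**Lemma 6.** Let $\varphi\in C^2(\mathbb R^d)$ have bounded gradient $\varphi'$ and bounded Hessian $\varphi''$. For each phase and each scalar $\psi\in C_c^\infty([0,T)\times\mathbb T^d)$,
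$$
\begin{aligned}
\int R^{0,\varepsilon}\varphi(u^{0,\varepsilon})\psi(0)&+\iint\Big[R\varphi(u)(\partial_t\psi+u\cdot\nabla\psi)-\varphi'(u)\cdot S\nabla\psi+\psi\,\varphi'(u)\cdot g\Big]\\
&=\iint\psi\,S:\big(\varphi''(u)\nabla u\big).
\end{aligned}\tag{4.1}
$$

*Proof.* Proposition 5 gives the following integrability on $Q$:
$$
R^{\pm1}\in L^\infty,\quad \nabla R,\,S\in L^2,\quad \partial_tR\in L^{5/3},\quad Ru\in L^{5/2},\quad g,\ \operatorname{div}(Ru\otimes u)\in L^1 .
$$
Hence $\Psi/R$ is an admissible test function in the momentum equation for every smooth test field $\Psi$. To justify this, extend $R$ evenly in time and mollify it. The resulting test functions converge boundedly a.e., their gradients converge in $L^2$, and their time derivatives converge in $L^{5/3}$. We obtain
$$
\partial_tu=\operatorname{div}(S/R)+k,\qquad k=-u\cdot\nabla u+(Sv+g)/R\in L^1(Q),\qquad u(0)=u^{0,\varepsilon}.
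$$

Let a superscript $\delta$ denote mollification in $x$. Then $u^\delta$ is absolutely continuous in time with values in $C^1$. The chain rule gives
$$
\partial_t\big(R\varphi(u^\delta)\big)+\operatorname{div}\big(Ru\varphi(u^\delta)\big)=R\varphi'(u^\delta)\cdot\big[\operatorname{div}(S/R)^\delta+k^\delta+u\cdot\nabla u^\delta\big].
$$
Multiply by $\psi$ and integrate by parts. Along a subsequence $\delta\to0$, we have $R\psi\varphi'(u^\delta)\to R\psi\varphi'(u)$ in $L^2H^1$ and boundedly a.e. Also $(S/R)^\delta\to S/R$ in $L^2$, and $k^\delta+u\cdot\nabla u^\delta\to(Sv+g)/R$ in $L^1$. In the limit the two terms containing $Sv$ cancel, which leaves (4.1). ∎

**Lemma 7.** For a.e. $t\in(0,T)$,
$$
E^\varepsilon(t)+\int_0^t\!\!\int\Big(\sum_i2\nu_iR_i|Du_i|^2+\sum_{i<j}f_{ij}|u_i-u_j|^2\Big)\le E^\varepsilon(0)+C\sqrt\varepsilon\,B_T. \tag{4.2}
$$

*Proof.* Use (4.1) with $\psi=\psi(t)$ and
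$$\varphi(\xi)=\lambda^2\big(\sqrt{1+|\xi|^2/\lambda^2}-1\big).$$
Then $|\varphi'(\xi)|\le|\xi|$ and $|\varphi''|\le C$. As $\lambda\to\infty$, $\varphi\to|\xi|^2/2$ in $C^2_{\rm loc}$.

By (3.3), $\zeta^4|w||u|\le3\zeta^4|w|^2$, so $|g||u|\in L^1(Q)$. Dominated convergence gives
$$
\Big[\int\tfrac12R|u|^2\Big]_0^t=\int_0^t\!\!\int(g\cdot u-S:\nabla u).
$$
The first identity in (3.9) still holds, because $\mathbf R\in W^{1,5/3}(Q)$ takes values in a compact subset of $(0,\infty)^N$. Summing over the phases, we find that the left side of (4.2) equals
$$
E^\varepsilon(0)-\varepsilon\sum_i\int_0^t\!\!\int R_i\nabla w_i:\nabla u_i-\varepsilon\sum_i\int_0^t\!\!\int\zeta_i^4\,w_i\cdot u_i .
$$
By (3.6) and Cauchy–Schwarz, the second term is at most $C\sqrt\varepsilon B_T$. By (3.3), the third is at most $\varepsilon^2\sum_i\iint\zeta_i^4|w_i|^2\le\varepsilon B_T$. ∎

## 5. Proof of Theorem 1

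We now attach the superscript $\varepsilon$ to the solution of Proposition 5, and put $G_i^\varepsilon=\sqrt{R_i^\varepsilon}\nabla u_i^\varepsilon$. Constants are independent of $\varepsilon$. Limits are taken along subsequences, diagonally in $T$.

By (3.6), (2.2) and conservation of mass, the following are bounded:

- $\sqrt{R_i^\varepsilon}$ in $L^\infty H^1$, $\sqrt{R_i^\varepsilon}u_i^\varepsilon$ in $L^\infty L^2$, and $\Pi^\varepsilon$ in $\mathcal V$;
- $G_i^\varepsilon$, $\nabla P^\varepsilon/\sqrt{K^\varepsilon}$ and $\sqrt{f_{ij}^\varepsilon}\,(u_i^\varepsilon-u_j^\varepsilon)$ in $L^2(Q)$.

Hölder's inequality, (3.1) and (3.6) also give
$$
\|\varepsilon R^\varepsilon\nabla w^\varepsilon\|_{L^1(Q)}\le C\varepsilon^{1/2},\qquad \|\varepsilon(\zeta^\varepsilon)^4w^\varepsilon\|_{L^1(Q)}\le C\varepsilon^{1/10}, \tag{5.1}
$$
$$
\iint\big(|S^\varepsilon|+|g^\varepsilon|+|S^\varepsilon||\nabla u^\varepsilon|\big)\le C. \tag{5.2}
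$$

**Step 1: densities and pressure.** Both $\nabla R^\varepsilon$ and $R^\varepsilon u^\varepsilon$ are bounded in $L^\infty L^{3/2}$. By the continuity equation, $R^\varepsilon\to R$ in $C([0,T];L^q)$ for $q<3$, and a.e. It follows that $\sqrt{R^\varepsilon}\to\sqrt R$ strongly in $L^2(Q)$ and weakly-$*$ in $L^\infty H^1$.

By Lemma 4, $P^\varepsilon\to P=P(\mathbf R)$ a.e. The bound on $\Pi^\varepsilon$ then gives $\Pi\in\mathcal V$, together with
$$
P^\varepsilon\to P\ \text{ in }L^1(Q),\qquad\nabla P^\varepsilon\rightharpoonup\nabla P\ \text{ in }L^{5/4}(Q).
$$
Let $G$ be the weak $L^2$ limit of $G^\varepsilon$, multiplied by $1_{\{R>0\}}$.

**Step 2: velocities.** Take $\varphi(\xi)=\arctan\xi_k$, where $1\le k\le d$. The identity
$$
\nabla\big(R^\varepsilon\varphi(u^\varepsilon)\big)=\sqrt{R^\varepsilon}\,(G^\varepsilon)^{\mathsf T}\varphi'(u^\varepsilon)+2\sqrt{R^\varepsilon}\varphi(u^\varepsilon)\nabla\sqrt{R^\varepsilon} \tag{5.3}
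$$
shows that $R^\varepsilon\varphi(u^\varepsilon)$ is bounded in $L^2W^{1,1}$. By (4.1) and (5.2), its time derivative is bounded in $L^1H^{-3}$. It therefore converges in $L^1(Q)$ and a.e.

Thus each component of $u^\varepsilon$ converges in $[-\infty,\infty]$ a.e. on $\{R>0\}$. The limit is finite by Fatou's lemma and the kinetic energy bound. Call the limiting vector $u$, and put $u=0$ on $\{R=0\}$.

**Step 3: nonlinear terms.** Fix $i$. Let $b^\varepsilon$ and $b$ be uniformly bounded functions with $b^\varepsilon\to b$ a.e. on $\{R_i>0\}$. We claim:

- (a) $b^\varepsilon\sqrt{R_i^\varepsilon}\to b\sqrt{R_i}$ in $L^2(Q)$.
- (b) $b^\varepsilon R_i^\varepsilon u_i^\varepsilon\to bR_iu_i$ in $L^1(Q)$.
- (c) $b^\varepsilon f_{ij}^\varepsilon(u_j^\varepsilon-u_i^\varepsilon)\to bf_{ij}(u_j-u_i)$ in $L^1(Q)$.
- (d) $\iint b^\varepsilon\alpha_i^\varepsilon\nabla P^\varepsilon\to\iint b\,\alpha_i\nabla P$.

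Claim (a) follows from Step 1 and dominated convergence.

The sequence in (b) is bounded in $L^{3/2}(Q)$ and converges a.e. on $\{R_i>0\}$. On $\{R_i=0\}$, its $L^1$ norm is at most $C\big(\iint_{\{R_i=0\}}R_i^\varepsilon\big)^{1/2}$, which tends to $0$.

By (H2), the sequence in (c) is bounded in $L^{3/2}(Q)$. It converges a.e. on $\{R_iR_j>0\}$. On the complement $f_{ij}=0$, and the $L^1$ norm there is at most $C\big(\iint_{\{R_iR_j=0\}}f_{ij}^\varepsilon\big)^{1/2}$, which tends to $0$.

For (d), consider first the set $\{\rho_i(P)>0\}$. There $\alpha_i^\varepsilon=R_i^\varepsilon/\rho_i(P^\varepsilon)\to\alpha_i$ a.e., and $\alpha_i=0$ wherever $R_i=0$. So $b^\varepsilon\alpha_i^\varepsilon\to b\alpha_i$ boundedly a.e. on this set. This can be paired with the weak convergence of $\nabla P^\varepsilon$ in $L^{5/4}$.

The remaining set is empty unless phase $i$ is a gas, in which case it is $\{P=0\}$. There $\nabla P=0$ a.e., and (2.2) gives
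$$
\iint_{\{P=0\}}\alpha_i^\varepsilon|\nabla P^\varepsilon|\le\Big(C_0\iint_{\{P=0\}}P^\varepsilon\Big)^{1/2}\Big(\iint\frac{|\nabla P^\varepsilon|^2}{K^\varepsilon}\Big)^{1/2}\to0 .
$$
This proves (d).

**Step 4: the equations.** Claim (b) gives the continuity equation. Next take $\varphi_\lambda(\xi)=\lambda\arctan(\xi_k/\lambda)$. This function is bounded, and
$$
|\varphi_\lambda(\xi)|\le|\xi|,\qquad|\varphi_\lambda'|\le1,\qquad|\varphi_\lambda''|\le1/\lambda .
$$
By (5.2), the right side of (4.1) has absolute value at most $C\|\psi\|_\infty/\lambda$.

Keep $\lambda$ fixed and let $\varepsilon\to0$ on the left side of (4.1), using (a)–(d) and (5.1). The initial term converges because the initial densities and momenta converge in $L^1$ and a.e. We obtain
$$
\begin{aligned}
\Big|\int R_i^0\varphi_\lambda(u_i^0)\psi(0)&+\iint\Big[R_i\varphi_\lambda(u_i)(\partial_t\psi+u_i\cdot\nabla\psi)-2\nu_i\sqrt{R_i}\,\varphi_\lambda'(u_i)\cdot G_i^s\nabla\psi\Big]\\
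&+\iint\psi\,\varphi_\lambda'(u_i)\cdot\Big[\sum_jf_{ij}(u_j-u_i)-\alpha_i\nabla P\Big]\Big|\le\frac{C\|\psi\|_\infty}\lambda .
\end{aligned}
$$
As $\lambda\to\infty$, $\varphi_\lambda(\xi)\to\xi_k$ and $\varphi_\lambda'(\xi)\to e_k$. Since $R_i|u_i|^2\in L^1(Q)$, dominated convergence gives the $k$-th component of the momentum equation.

The same two limits in (5.3), with $\varphi=\varphi_\lambda$, give (1.4).

**Step 5: energy.** Let $\varepsilon\to0$ in (4.2), using (3.5). Fatou's lemma applies to the kinetic energy, to $F$ and to the drag dissipation. Weak lower semicontinuity applies to the viscous term. This proves (1.5) and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Under (1.2), $B_T$ is independent of $T$. By lower semicontinuity, $\|\sqrt{R_i}\|_{H^1}$, $\|\sqrt{R_i}u_i\|_2$ and $\|P\|_1$ are essentially bounded on $(0,\infty)$, and
$$
\theta(t):=\|\nabla\Pi\|_2+\sum_i\|G_i\|_2+\sum_{i<j}\big\|\sqrt{f_{ij}}\,(u_i-u_j)\big\|_2
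$$
belongs to $L^2(0,\infty)$. Test functions independent of $x$ show that the masses and the total momentum are conserved. The estimates below hold for a.e. $t$, with constants independent of $t$.

**Pressure.** Put $\Pi_\infty=\sqrt{1+P_\infty}$ and $Y=\sum_iR_i/\rho_i(P_\infty)-1$. The definition of $P_\infty$ gives $\int Y=0$. We can write $Y=\omega(\Pi-\Pi_\infty)$, where
$$
\omega=\sum_i\alpha_iq_i(P),\qquad q_i(p)=\frac{\rho_i(p)/\rho_i(P_\infty)-1}{\sqrt{1+p}-\Pi_\infty}.
$$
Each $q_i$ extends to a positive continuous function on $[0,\infty)$. By Chebyshev's inequality, $P\le C$ on at least half of the torus, so $\int\omega\ge c>0$.

On $\{P\le2P_\infty\}$ we have $\omega\le C$. Elsewhere $\omega\le CY\le C\varrho$. Hence $\|\omega\|_2\le C$. Writing $\bar\Pi=\int\Pi$ and using $\int Y=0$, we get
$$
|\bar\Pi-\Pi_\infty|\int\omega=\Big|\int\omega(\Pi-\bar\Pi)\Big|\le C\|\nabla\Pi\|_2 .
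$$
Therefore
$$
\|\Pi-\Pi_\infty\|_{H^1}\le C\theta, \tag{6.1}
$$
which is the first integral estimate.

It follows that $\|Y\|_1\in L^2(0,\infty)$. The function $Y$ is bounded in $W^{1,3/2}$ and Lipschitz in time with values in $W^{-1,3/2}$. So it is uniformly continuous with values in $L^1$, and thus $\|Y(t)\|_1\to0$. Since $|Y|\ge\min_i|\rho_i(P)/\rho_i(P_\infty)-1|$, we conclude that $P(t)\to P_\infty$ in measure.

**Velocities.** Let $\kappa>0$. Put $m=\sum_iR_iu_i$ and $\bar u=m/\varrho$, with $\bar u=0$ where $\varrho=0$. The identity
$$\kappa\sum_iR_i|u_i-\bar u|^2=\sum_{i<j}f_{ij}|u_i-u_j|^2$$
gives
$$
\|\sqrt{R_i}(u_i-\bar u)\|_2\le C\theta. \tag{6.2}
$$
By (1.4),
$$
\nabla m-\bar u\otimes\nabla\varrho=\sum_i\Big(\sqrt{R_i}\,G_i+2\sqrt{R_i}(u_i-\bar u)\otimes\nabla\sqrt{R_i}\Big),
$$
and this has $L^1$ norm at most $C\theta$.

Let $\chi\in[0,1]$ be a smooth function of $\Pi$ that equals $0$ for $P\le P_\infty/2$ and $1$ for $P\ge P_\infty$. Where $P\ge P_\infty/2$, we have $\varrho\ge c_0:=\min_i\rho_i(P_\infty/2)$. Put
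$$V=\chi\bar u=m\,\frac{\chi}{\max(\varrho,c_0)} .$$
Both factors are in $W^{1,1}$ and the second is bounded. The product of $|m|$ with the gradient of the second factor is bounded by $C\sqrt\varrho|\bar u|(|\nabla\Pi|+|\nabla\sqrt\varrho|)\in L^1$. So the product rule applies:
$$
\nabla V=\frac\chi\varrho(\nabla m-\bar u\otimes\nabla\varrho)+\bar u\otimes\nabla\chi,\qquad\|\nabla V\|_1\le C\theta .
$$
Let $\bar V=\int V$. The Sobolev–Poincaré inequality and (6.1) give
$$
\int\varrho|\bar u-\bar V|\le\|\varrho\|_3\|V-\bar V\|_{3/2}+\|\sqrt\varrho\,\bar u\|_2\|\sqrt\varrho\|_3\|1-\chi\|_6\le C\theta .
$$
Conservation of momentum now gives $|\bar V-u_\infty|\le C\theta$. Together with (6.2), this yields $\|R_i(u_i-u_\infty)\|_1\le C\theta$. ∎

## 7. Proof of Theorem 3

Phases with $\sigma_i=0$ are treated as before. For a phase with $\sigma>0$, add $\sigma R\Delta R\,I$ to $S$ and $-\sigma\Delta R\nabla R$ to $g$. Add $\frac\sigma2\int|\nabla R|^2$ to $E$ and $H$, and $a\sigma\int|\Delta R|^2$ to $\mathcal D$.

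**Fixed $\varepsilon$.** For Galerkin solutions,
$$
\int R\nabla\Delta R\cdot w=-\frac d{dt}\int\frac12|\nabla R|^2-a\int|\Delta R|^2,
$$
so (3.6) holds as before. The new part of $g_n$ is bounded in $L^{5/4}(Q)$. The new terms converge as $n\to\infty$, because $\Delta R_n$ converges weakly and $\nabla R_n$ strongly in $L^2(Q)$. Hence Proposition 5 and Lemma 6 remain valid.

Since $R\in L^\infty(Q)\cap L^2H^2$, the Gagliardo–Nirenberg inequality gives $\nabla R\in L^4(Q)$. Then $|u|\le\sqrt\zeta+2a|v|\in L^4(Q)$. It follows that $|g||u|\in L^1(Q)$ and $\partial_tR\in L^2(Q)$. In Lemma 7, the capillary work is therefore
$$\sigma\int\Delta R\,\partial_tR=-\frac d{dt}\,\frac\sigma2\int|\nabla R|^2,$$
and (4.2) holds.

**The limit $\varepsilon\to0$.** Now $R^\varepsilon$ is bounded in $L^\infty H^1\cap L^2H^2$. So $\Delta R^\varepsilon$ converges weakly in $L^2(Q)$, while $\nabla R^\varepsilon$ converges strongly in $L^2(Q)$ and is bounded in $L^{10/3}(Q)$. The only bound of Section 5 that is lost is the one on $|S^\varepsilon||\nabla u^\varepsilon|$.

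To replace it, take a smooth $\beta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For integers $L\ge1$ put $\beta_L=\beta(R^\varepsilon/L)$. Then
$$\iint\beta_L|S^\varepsilon||\nabla u^\varepsilon|\le C_L .$$
The function $\beta_L\psi$ belongs to $L^\infty(Q)\cap H^1(Q)$, so it is admissible in (4.1). This gives (4.1) with every integrand multiplied by $\beta_L$, plus a term $\iint\psi e^\varepsilon$ containing the derivatives of $\beta_L$. For $\varphi=\varphi_\lambda$, the continuity equation gives
$$
|e^\varepsilon|\le C\,1_{\{R^\varepsilon\ge L\}}\Big(\sqrt{R^\varepsilon}\,|\varphi_\lambda(u^\varepsilon)|\,|G^\varepsilon|+\frac{|S^\varepsilon|}{R^\varepsilon}|\nabla R^\varepsilon|\Big).
$$
The quotient $|S^\varepsilon|/R^\varepsilon$ is bounded in $L^2(\{R^\varepsilon\ge1\})$, and $|\{R^\varepsilon\ge L\}|\le C/L$. So the second term has $L^1$ norm at most $CL^{-1/5}$. The first is bounded in $L^1$ for fixed $\lambda$.

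Step 2 of Section 5 now applies to $\beta_LR^\varepsilon\varphi_1(u^\varepsilon)$ for each $L$. A diagonal argument gives $u^\varepsilon\to u$ a.e. on $\{R>0\}$, and (a)–(d) follow. By (a),
$$
\limsup_{\varepsilon\to0}\|e^\varepsilon\|_{L^1(Q)}\le r_L:=C\big\|1_{\{R\ge L/2\}}\sqrt R\,u\big\|_{L^2(Q)}+CL^{-1/5}.
$$
The number $r_L$ is independent of $\lambda$ and tends to $0$ as $L\to\infty$.

The capillary terms converge because $\beta_LR^\varepsilon\varphi_\lambda'(u^\varepsilon)$ and $\beta_L\varphi_\lambda'(u^\varepsilon)\cdot\nabla R^\varepsilon$ converge strongly in $L^2(Q)$. For the latter we use that $\nabla R=0$ a.e. on $\{R=0\}$.

We thus obtain the inequality of Step 4 of Section 5, including the capillary terms, with the cutoff in every integrand and with right side $\|\psi\|_\infty(C_L/\lambda+r_L)$. Letting first $\lambda\to\infty$ and then $L\to\infty$ gives the momentum equation.

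Identity (1.4) and the energy inequality follow as before. Section 6 is unchanged, since $\int\Delta R\,\nabla R=0$ preserves the total momentum. ∎
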